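\documentclass[11pt]{article}

\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\abs}[1]{\lvert #1 \rvert}

\title{Thin Hypergeometric Monodromy Groups in Every Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove the conjecture that the hypergeometric monodromy group of the Dwork family is thin in every degree $n\ge4$.
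The same method shows that the degree-six group C-32, proved thin by Riestenberg--Taha--Trettel--Wienhard, is the first member of a family of thin symplectic groups with one member in each even degree $n\ge6$.
We then give a pinching condition on the parameters, with an optimal constant, under which a hypergeometric group of any degree is a free product.
It follows that a positive proportion of all integral symplectic hypergeometric groups of degree $n$ are thin, uniformly in $n$, and likewise for the orthogonal groups of odd degree.
No proof uses a computer calculation.
\end{abstract}

\section{Introduction}

A group generated by elements of $\GL_n(\ZZ)$ is automatically discrete, and its Zariski closure can often be identified.
Its index in the integer points of that closure is much harder to find.
The group is called \emph{arithmetic} if this index is finite and \emph{thin} if it is infinite.

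Sarnak \cite[\S3.5]{Sar14} asked which alternative holds for the monodromy groups of the hypergeometric equation.
These are the groups $\Gamma(f,g)$ generated by the companion matrices of two coprime products $f,g$ of cyclotomic polynomials of the same degree $n$.
The best known examples are the \emph{Dwork groups}, given by
\[ f=(x-1)^n,\qquad g=1+x+\dots+x^n .\]
They come from the Calabi--Yau hypersurfaces $x_0^{n+1}+\dots+x_n^{n+1}=(n+1)\psi\,x_0\cdots x_n$.
It has been conjectured that they are all thin; see \cite[\S3.5]{Sar14} and \cite[Example 1]{BDN25}.

Brav--Thomas \cite{BT14} proved by ping pong that seven symplectic groups of degree four are thin, the Dwork group among them, and Filip--Fougeron \cite{FF21} and Singh--Singh \cite{SS24} extended their method.
The 458 symplectic groups of degree six were tabulated by Bajpai--Dona--Singh--Singh \cite{BDSS21}.
The work of Bajpai--Dona--Nitsche \cite{BDN25,BDN26}, which covers the Dwork group of that degree, left three of them undecided.
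Riestenberg--Taha--Trettel--Wienhard \cite{RTTW26} finished the table.
They showed that C-47 and C-55 are arithmetic, and they used a computer-verified cone cut out by 33 inequalities to show that C-32 is thin, with projective image $\ZZ\ast\ZZ/6$.
Orthogonal groups of degree five were treated by Bajpai--Nitsche \cite{BN24} and Filip \cite{Fil21}.

Much less is known in large degree.
There are infinite families of arithmetic groups \cite{SV14,Sah26}, and Fuchs--Meiri--Sarnak \cite{FMS14} found infinite families of thin groups in real rank one.
Extending the Hodge-theoretic method of Filip \cite{Fil21}, Yu--Zhang \cite{YZ26} recently proved thinness for classes of variations of Hodge structure of any rank, with Hodge numbers $(h,1,1,h')$ or $(h,1,1,1,h)$.
This gave a second proof for C-32; see also Bronstein--Davalo--Li \cite{BDL26}.
Those variations have weight three or four, whereas the Dwork variation has weight $n-1$.

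This paper proves the following results, with no bound on the degree or the weight.
\begin{itemize}
\item For every $n\ge4$ the Dwork group is thin. It is $\ZZ\ast\ZZ/(n+1)$ for even $n$ and $\ZZ/2\ast\ZZ/(n+1)$ for odd $n$ (Theorems~\ref{thm:even} and~\ref{thm:odd}). To our knowledge no case with $n\ge7$ was known.
\item For every even $n\ge6$ the group with $f=(x-1)^{n-2}(x^2-x+1)$ and $g=x^n+1$ is thin, with projective image $\ZZ\ast\ZZ/n$ (Theorem~\ref{thm:even}). The case $n=6$ is C-32.
\item Attach to $(f,g)$ the function that counts roots of $f$ minus roots of $g$ in arcs centred at $1$. If its minimum is at least $2$ and its maximum is at most three times its minimum, then $\Gamma(f,g)$ is $\ZZ\ast\ZZ$ or $\ZZ\ast\ZZ/2$. This holds for arbitrary real parameters, and in that generality the constant three is optimal (Theorem~\ref{thm:pinched}).
\item There is an absolute constant $c>0$ such that, for every $n\ge4$, a proportion at least $c$ of the symplectic ($n$ even) or orthogonal ($n$ odd) groups of degree $n$ are thin (Theorem~\ref{thm:proportion}).
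\end{itemize}
We do not obtain a complete classification beyond degree six, and we do not know whether the proportion of thin groups tends to one.

Like Brav--Thomas, we look for invariant cones.
The difference is that we first use Levelt's rigidity theorem to replace the companion matrices by a pair built from an upper and a lower triangular matrix, in the manner of a series connection of linear systems.
For the first two results, invariance of the cone then reduces to positivity properties of Chebyshev polynomials.
For the third, the diagonal blocks are hyperbolic hypergeometric groups in the sense of \cite{FMS14}, and the cone is a product of light cones.

\paragraph{Use of AI.} The arguments and the text of this paper were produced by an AI system. All computations can be checked by hand.

\section{Hypergeometric monodromy groups}

Throughout, $\alpha,\beta\in\RR^n$ are parameters for which
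\[
 f(x)=\prod_{j=1}^n\bigl(x-e^{2\pi i\alpha_j}\bigr),\qquad
 g(x)=\prod_{j=1}^n\bigl(x-e^{2\pi i\beta_j}\bigr)
\]
have real coefficients and no common root.
The monodromy group of the corresponding hypergeometric equation is $\Gamma(f,g)=\langle A,B\rangle$, where $A$ and $B$ are the companion matrices of $f$ and $g$.
We put $T=BA^{-1}$, so that $T-I$ has rank one.
We use three facts from Beukers--Heckman \cite{BH89}.
\begin{enumerate}
\item[(a)] (Levelt; \cite[Theorem 3.5]{BH89}.) Any two matrices with characteristic polynomials $f$ and $g$ whose difference has rank one are simultaneously conjugate to $A$ and $B$.
\item[(b)] (\cite[Proposition 3.3, Theorem 4.3]{BH89}.) The group $\Gamma(f,g)$ is irreducible on $\CC^n$ and preserves a nondegenerate Hermitian form.
\item[(c)] (\cite[Theorem 6.5]{BH89}.) Suppose that $\Gamma(f,g)$ has infinite image in $\PGL_n(\CC)$ and is primitive, that is, it does not permute the summands of any nontrivial direct sum decomposition. Then its Zariski closure is $\Sp(n,\CC)$ if $f(0)=g(0)$, and $\mathrm O(n,\CC)$ if $f(0)=-g(0)$.
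\end{enumerate}

Let $\cH_n$ be the finite set of ordered pairs $(f,g)$ of coprime products of cyclotomic polynomials of degree $n$ with $f(0)=(-1)^ng(0)$.
For even $n$ these are the symplectic pairs.
For odd $n$ the last condition is automatic and the pairs are orthogonal.

\begin{lemma}\label{lem:thin}
Let $n\ge4$ and $(f,g)\in\cH_n$, with $\tr A\ne\tr B$.
Suppose that the image of $\Gamma=\Gamma(f,g)$ in $\PGL_n(\RR)$ is a free product of two nontrivial cyclic groups, not both of order two.
Then $\Gamma$ is Zariski dense in $\Sp(n,\CC)$ for even $n$ and in $\mathrm O(n,\CC)$ for odd $n$, and it is thin.
\end{lemma}

\begin{proof}
The only possible scalars in $\Gamma$ are $\pm I$, so $\Gamma$ is virtually free and not virtually abelian.
Suppose that $\Gamma$ permutes the summands of a nontrivial decomposition of $\CC^n$.
By (b) it does so transitively.
If $T$ moves a summand, that summand meets the hyperplane $\ker(T-I)$ trivially.
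Then all summands are lines and $\Gamma$ is virtually abelian.
If $T$ moves no summand, then $A$ and $B$ induce the same transitive permutation, and both have trace zero.
Both cases are excluded, so $\Gamma$ is primitive and (c) applies.

The invariant bilinear form may be taken rational.
In the orthogonal case it is indefinite, as $\Gamma$ is infinite, and $n\ge5$, so it is isotropic over $\QQ$ by Meyer's theorem.
In both cases the group of integer points therefore contains a unipotent copy of $\ZZ^2$.
A virtually free group contains no $\ZZ^2$, so $\Gamma$ has infinite index.
\end{proof}

\section{The symplectic Dwork groups and the C-32 family are thin}\label{sec:even}

Our criterion is stated in terms of the Chebyshev polynomials $[k]\in\ZZ[y]$, defined for $k\in\ZZ$ by $[k](2\cos\theta)=\sin k\theta/\sin\theta$.
They satisfy $[0]=0$, $[1]=1$, $[k+1]=y[k]-[k-1]$, $[-k]=-[k]$, and
\begin{equation}\label{eq:gen}
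 \sum_{k\ge1}[k](y)\,x^k=\frac1{x+x^{-1}-y}.
\end{equation}
The Clebsch--Gordan formula says that
\begin{equation}\label{eq:CG}
 [k][l]=[k-l+1]+[k-l+3]+\dots+[k+l-1]\qquad(k\ge l\ge1).
\end{equation}
Modulo $[N]$ we have $[N+j]\equiv-[N-j]$.
If $k<N$, each term of \eqref{eq:CG} with index above $N$ therefore cancels against an earlier term.
This gives the familiar \emph{fusion rule}: for $1\le k,l<N$, the product $[k][l]$ is congruent modulo $[N]$ to a sum of some of $[1],\dots,[N-1]$.

For an $m\times m$ matrix $Y$ put
\[ W(Y)=\begin{pmatrix}Y&-I\\ I&0\end{pmatrix}.\]
Its characteristic polynomial is $\det(x^2-xY+1)$.

\begin{lemma}\label{lem:criterion}
Let $N\ge2$, and let $L,U$ be real $m\times m$ matrices with $[N](U)=0$ and $[N-1](U)=I$.
Suppose that a nonempty set $K\subset\RR^m\setminus\{0\}$ is closed under addition and is mapped into itself by $[k](L)$ for all $k\ge1$ and by $[l](U)$ for $1\le l<N$.
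Then the images of $W(L)$ and $W(-U)$ in $\PGL_{2m}(\RR)$ generate the free product $\ZZ\ast\ZZ/N$.
\end{lemma}

\begin{proof}
Let $E=\diag(I,-I)$. By induction, for all $k\in\ZZ$,
\[ W(Y)^kE=H_k(Y):=\begin{pmatrix}[k+1](Y)&[k](Y)\\ {}[k](Y)&[k-1](Y)\end{pmatrix}.\]
Also $-W(-U)=EW(U)E$.
Thus $W(L)$ has infinite projective order, $W(-U)$ has projective order $N$, and
\[ W(L)^k\,W(-U)^l=\pm H_k(L)H_l(U).\]
It remains to show that a product $H_{k_1}(L)H_{l_1}(U)\cdots H_{k_r}(L)H_{l_r}(U)$ with $r\ge1$, $k_i\ne0$ and $1\le l_i<N$ is not scalar.

Change the sign of the factors with $k_i<0$.
Then the off-diagonal blocks of every factor preserve $K$, and each diagonal block either preserves $K$ or is zero.
A block of the product is thus a sum of terms, each of which preserves $K$ or is zero.
The first factor has a nonzero diagonal block.
Following it by off-diagonal blocks of the other $2r-1$ factors gives a term that preserves $K$ and lies in an off-diagonal block of the product.
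That block preserves $K$, so it is nonzero.
\end{proof}

We apply the criterion to four families of groups.

\begin{theorem}\label{thm:even}
Let $n\ge4$ be even.
Let $f=(x-1)^n$ or, if $n\ge6$, let $f=(x-1)^{n-2}(x^2-x+1)$.
Let $g=x^n+1$ and $N=n$, or let $g=1+x+\dots+x^n$ and $N=n+1$.
Then the image of $\Gamma(f,g)$ in $\PSp(n,\RR)$ is $\ZZ\ast\ZZ/N$, and $\Gamma(f,g)$ is Zariski dense and thin.
In particular, the Dwork group of degree $n$ is thin and isomorphic to $\ZZ\ast\ZZ/(n+1)$.
\end{theorem}

We first construct $L$ and $U$, including a case needed in Section~\ref{sec:odd}.
Let $m\ge2$, and take one of the following choices, where $1\le i\le m$:
\[
 \text{(I)}\quad N\in\{2m,2m+1\},\quad u_i=2\cos\frac{(2i-1)\pi}N;\qquad\quad
 \text{(II)}\quad N=m+1,\quad u_i=2\cos\frac{i\pi}N.
\]
The $u_i$ are distinct roots of $[N]$.
We have $u_1=2\cos(\pi/N)>0$, and $[k](u_1)>0$ for $1\le k<N$.
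Let $a\in\{1,2\}$, where $a=1$ is allowed only in case (I) with $N\ge6$; in that case $u_2\ge0$.
Put $a_1=a$, $a_2=\dots=a_m=2$ and $d_i=a_i+u_i>0$.
Define triangular matrices by
\begin{equation}\label{eq:LU}
 (Ls)_j=a_js_j+\sum_{i>j}d_is_i,\qquad (Us)_j=u_js_j+\sum_{i<j}d_is_i\qquad(s\in\RR^m).
\end{equation}
Let $\one_r=(1,\dots,1,0,\dots,0)$ with $r$ ones, and let $\one=\one_m$. Then
\[ (L+U)s=\ell(s)\one,\qquad\text{where }\ell(s)=\sum_id_is_i .\]
The matrix $U$ is diagonalizable and $[N](U)=0$. In case (I) also $[N-1](U)=I$.

Write $s\ge0$ if all coordinates of $s$ are nonnegative. We use the two convex cones
\[
 K_0=\{s:[k](U)s\ge0\text{ for }1\le k<N\},\qquad
 \cD=\{s:s_1\ge s_2\ge\dots\ge s_m\ge0\}.
\]
The cone $K_0$ lies in the nonnegative orthant, and by the fusion rule it is preserved by $[l](U)$ for $1\le l<N$.
The cone $\cD$ is spanned by $\one_1,\dots,\one_m$.

\begin{lemma}\label{lem:U}
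We have $\cD\subseteq K_0$.
\end{lemma}

\begin{proof}
Put $P_j=\prod_{i\le j}(y-u_i)$ and $R_j=\prod_{i\le j}(y+a_i)$.
For a polynomial $\phi$, let $\lambda_j(\phi)$ be the sum of the residues of $\phi/P_j$ at $u_1,\dots,u_j$.
Call a polynomial \emph{positive} if it is a nonnegative combination of the $[k]$ with $k\ge1$.
By \eqref{eq:CG}, products of positive polynomials are positive. In particular each $R_j$ is positive.

\emph{Step 1: if $1\le k<N$ and $h$ is positive of degree less than $m$, then $\lambda_j([k]h)\ge0$.}
Since $m<N$ and $P_j$ divides $[N]$, the fusion rule reduces this to $h=1$.
By \eqref{eq:gen} and partial fractions,
\begin{equation}\label{eq:lambda}
 \sum_{k\ge1}\lambda_j([k])x^k=\frac1{P_j(x+x^{-1})}=\frac{x^j}{\prod_{i\le j}(1-u_ix+x^2)}.
\end{equation}
For an integer $p\ge1$ and $0<\theta<\pi/p$, the $q$-binomial theorem reads
\[
 \prod_{t=0}^{p}\bigl(1-xe^{i(p-2t)\theta}\bigr)^{-1}=\sum_{k\ge0}b_kx^k,\qquad
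 b_k=\prod_{t=1}^p\frac{\sin(k+t)\theta}{\sin t\theta}.
\]
In case (I) take $p=2j-1$ and $\theta=\pi/N$, so that \eqref{eq:lambda} equals $x^j\sum b_kx^k$.
For $0\le k<N$, either all factors of $b_k$ are positive or one of them vanishes, as required.
In case (II) take $p=2j$ and $\theta=\pi/2N$, so that \eqref{eq:lambda} equals $x^j(1-x)\sum b_kx^k$.
Here $b_0=1$, and for $k\ge1$ with $k+j<N$ we have $b_k/b_{k-1}=\sin((k+2j)\theta)/\sin k\theta>1$, because $(k+j)\theta<\pi/2$.

\emph{Step 2: $\abs{[k](u_j)}\le[k](u_1)$ for $1\le k<N$.}
Fix $j$, and choose $k$ maximizing $\rho=\abs{[k](u_j)}/[k](u_1)$.
Evaluating the fusion rule for $[k]^2$ at $u_j$ and at $u_1$ gives $\rho^2\le\rho$.

\emph{Step 3: $\one_r\in K_0$.}
Solving a triangular system shows that the $j$th coordinate of $(y-U)^{-1}\one_r$ is $h_j/P_j$, where
\[
 h_j=\begin{cases}R_{j-1}&\text{if }j\le r,\\ (R_r-P_r)(y+2)^{j-r-1}&\text{if }j>r.\end{cases}
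\]
Hence the $j$th coordinate of $[k](U)\one_r$ is $\lambda_j([k]h_j)$.
Let $1\le k<N$, and note that $\deg h_j<m$.
For $j\le r$ this coordinate is nonnegative by Step~1.

For $j=r+1$ it equals $c_j-[k](u_j)$, where $c_i=\lambda_i([k]R_{i-1})$.
Since $\lambda_{i-1}(\phi)=\lambda_i((y-u_i)\phi)$, Step~1 gives
\[ c_i-c_{i-1}=(a_{i-1}+u_i)\,\lambda_i([k]R_{i-2})\ge0\qquad(i\ge2).\]
So $c_j\ge c_1=[k](u_1)\ge[k](u_j)$, by Step~2.

For $j\ge r+2$ it suffices, by Step~1, to show that $(y+2)(R_r-P_r)$ is positive.
Say that $\phi'$ \emph{dominates} $\phi$ if both $\phi'\pm\phi$ are positive.
Domination is preserved by products, because
\[ 2(\phi'\chi'\pm\phi\chi)=(\phi'+\phi)(\chi'\pm\chi)+(\phi'-\phi)(\chi'\mp\chi).\]
Now $y+2$ dominates each $y-u_i$. Since $a\ge1$ and $0<u_1<2$, the first of the polynomials
\begin{align*}
 (y+2)(y+a)&=[3]+(2+a)[2]+(1+2a)[1],\\
 (y+2)(y-u_1)&=[3]+(2-u_1)[2]+(1-2u_1)[1]
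\end{align*}
dominates the second. Therefore $(y+2)R_r$ dominates $(y+2)P_r$.
\end{proof}

\begin{lemma}\label{lem:L}
Suppose that $s\ge0$ and $d_2s_2\ge(2-a)s_1$.
Then $(L-2)s\in\cD$, and $[k](L)s\in ks+\cD$ for all $k\ge1$.
\end{lemma}

\begin{proof}
The first claim follows from the identity
\[ (L-2)s=\bigl(d_2s_2-(2-a)s_1\bigr)\one_1+\sum_{i\ge3}d_is_i\one_{i-1},\]
which holds for all $s\in\RR^m$.
Since $d_2-(2-a)=a+u_2>0$, the identity also shows that, in the basis $\one_1,\dots,\one_m$, the matrix of $L$ is triangular with nonnegative entries and diagonal $(a,2,\dots,2)$.
With $y=x+x^{-1}$, equation \eqref{eq:gen} gives
\[ \sum_{k\ge1}\bigl([k](L)s-ks\bigr)x^k=(y-2)^{-1}(y-L)^{-1}(L-2)s .\]
In this basis, the entries of $(y-2)^{-1}(y-L)^{-1}$ are nonnegative combinations of products of
\[ (y-2)^{-1}=\sum_{k\ge1} kx^k\qquad\text{and}\qquad (y-2)^{-1}(y-1)^{-1}=\sum_{k\ge1}\bigl(k-[k](1)\bigr)x^k .\]
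Both series have nonnegative coefficients, which proves the second claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:even}]
Take case (I) with $m=n/2$, and choose $a$ so that $f=(x-1)^{n-2}(x^2-ax+1)$.
The polynomials $f,g$ are coprime because $n$ is even.
They are the characteristic polynomials of $W(L)$ and $W(-U)$, and these two matrices differ by a matrix of rank one.
By (a) we may take $A=W(L)$ and $B=W(-U)$.
We now construct a set $K$ as in Lemma~\ref{lem:criterion}.

First let $a=2$, and put $K=\{s\in K_0:s_1>0\}$.
For $1\le l<N$, the map $[l](U)$ preserves $K_0$ and multiplies $s_1$ by $[l](u_1)>0$, so it preserves $K$.
By Lemmas~\ref{lem:U} and~\ref{lem:L}, so does $[k](L)$ for every $k\ge1$.

Now let $a=1$, so that $N\ge6$, $u_2\ge0$ and $d_2\ge2$.
Put $r_0=d_1/(u_1-u_2)$, so that $r_0\ge d_1/u_1>1$, and let
\[
 K_2=\{s\in K_0: s_1>0,\ s_2\le2r_0s_1\},\qquad K_1=\{s\in K_2: s_2\ge s_1/2\}.
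\]
The cone $K_1$ contains $\one$.
Let $K$ be the set of nonempty finite sums of vectors $[k](L)s$ with $k\ge1$ and $s\in K_1$.
By \eqref{eq:CG} it is preserved by every $[k](L)$ with $k\ge1$.
Lemmas~\ref{lem:U} and~\ref{lem:L} give $K_1\subseteq K\subseteq K_2$.
Since $[1](U)=[N-1](U)=I$, it remains to check that $[l](U)K_2\subseteq K_1$ for $2\le l\le N-2$.

The matrix $U$ multiplies the linear forms $s_1$ and $s_2-r_0s_1$ by $u_1$ and $u_2$.
So $[l](U)$ sends the ratio $r=s_2/s_1\in[0,2r_0]$ to $r_0+\rho_l(r-r_0)$, where
\[ \rho_l=\frac{[l](u_2)}{[l](u_1)}=\frac{3-4\sin^2(l\pi/N)}{3-4\sin^2(\pi/N)}.\]
The last denominator is at least $2$, so $-1/2\le\rho_l\le\rho_2=u_2/u_1<1$.
The new ratio is therefore at most $2r_0$ and at least
\[ (1-\abs{\rho_l})\,r_0\ge\min(r_0/2,\ d_1/u_1)>1/2 .\]

In both cases Lemma~\ref{lem:criterion} shows that the projective image is $\ZZ\ast\ZZ/N$.
Since $\tr A>0\ge\tr B$, Lemma~\ref{lem:thin} gives Zariski density and thinness.
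For the Dwork group $B^{n+1}=I$, so the group itself is $\ZZ\ast\ZZ/(n+1)$.
\end{proof}

\section{The orthogonal Dwork groups are thin}\label{sec:odd}

In odd degree we use the ping pong lemma in its usual form \cite[Prop.~III.12.4]{LS01}.

\begin{lemma}\label{lem:pingpong}
Let a group $G$ be generated by nontrivial subgroups $G_1,G_2$ with $\abs{G_2}>2$.
Suppose that $G$ acts on a set with disjoint nonempty subsets $X,Y$, and that $(G_1\setminus\{1\})Y\subseteq X$ and $(G_2\setminus\{1\})X\subseteq Y$.
Then $G=G_1\ast G_2$.
\end{lemma}

Our table is modelled on the Tits--Vinberg argument \cite{Vin71} for reflections in the sides of a polygon, with matrices in place of the entries of the Cartan matrix.

\begin{theorem}\label{thm:odd}
Let $n\ge5$ be odd. The Dwork group of degree $n$ is isomorphic to $\ZZ/2\ast\ZZ/(n+1)$.
It is Zariski dense in $\mathrm O(n,\CC)$ and thin.
\end{theorem}

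\begin{proof}
Write $n=2m+1$, and take $L,U$ from \eqref{eq:LU} in case (II) with $a=2$. Thus $2N=n+1$.
On $\RR\oplus\RR^m\oplus\RR^m$ define
\[
 A(r,p,q)=(r+\ell(p),\ Lp+q,\ -p),\qquad S(r,p,q)=(r,\ Up-q+2r\one,\ p),
\]
and put $B=-S$.
The characteristic polynomial of $A$ is $(x-1)^n$.
That of $S$ is
\[ (x-1)\prod_{i=1}^m(x^2-u_ix+1)=\frac{x^{2N}-1}{x+1}.\]
So $S$ has order $2N$, and $B$ has characteristic polynomial $1+x+\dots+x^n$.
The map $A-B$ sends $(r,p,q)$ to $(2r+\ell(p))(1,\one,0)$ and has rank one.
By (a), $\langle A,B\rangle$ is the Dwork group.
The element $B^{-1}A$ fixes a hyperplane pointwise and has determinant $-1$.
Hence $J=S^{-1}A=-B^{-1}A$ is an involution.

For $\xi=(r,p,q)$ and $k\in\ZZ/2N$, let $e_k(\xi)\in\RR^m$ be the middle component of $S^k\xi$. Then
\begin{equation}\label{eq:rec}
 e_0(\xi)=p,\qquad e_{-1}(\xi)=q,\qquad e_{k+1}(\xi)+e_{k-1}(\xi)=Ue_k(\xi)+2r\one .
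\end{equation}
Define polynomials $\Theta_k$ by $\Theta_k(2\cos\theta)=(1-\cos k\theta)/(1-\cos\theta)$.
They satisfy $\Theta_{k+1}+\Theta_{k-1}=y\Theta_k+2$, and
\begin{equation}\label{eq:fejer}
 \Theta_k=[k]+2[k-1]+\dots+2[1]\qquad(k\ge1).
\end{equation}
The matrix $\Theta_k(U)$ depends only on $\pm k$ modulo $2N$.
Put $M_k=\Theta_k(U)(L+2)-2$. Then
\begin{equation}\label{eq:M}
 M_0=-2,\qquad M_{\pm1}=L,\qquad M_{k+1}+M_{k-1}=UM_k+2(L+U).
\end{equation}
We claim that
\begin{equation}\label{eq:J}
 e_k(J\xi)=e_{-k}(\xi)+M_ke_0(\xi).
\end{equation}
For $k=0$ both sides equal $-p$, and for $k=1$ both equal $Lp+q$.
Both sides satisfy the recurrence in \eqref{eq:rec} with $r+\ell(p)$ in place of $r$, which proves the claim.

For $k\not\equiv0\pmod{2N}$, the matrix
\[ M_k-2=\Theta_k(U)(L-2)+4\bigl(\Theta_k(U)-1\bigr)\]
preserves $K_0$.
Indeed, we may assume $1\le k\le N$.
Then $\Theta_k(U)$ and $\Theta_k(U)-1$ preserve $K_0$ by \eqref{eq:fejer}, and $L-2$ preserves $K_0$ by Lemmas~\ref{lem:U} and~\ref{lem:L}.

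For $j\in\ZZ/2N$ let
\[ X_j=\bigl\{\xi:\ -e_j(\xi)\in K_0\setminus\{0\},\ \ e_k(\xi)+e_j(\xi)\in K_0\text{ for all }k\ne j\bigr\}.\]
If $\xi\in X_j$, then $e_k(\xi)\in K_0\setminus\{0\}$ for all $k\ne j$.
As $K_0$ lies in the nonnegative orthant, the $X_j$ are pairwise disjoint.
Clearly $SX_j=X_{j-1}$.
The vector $\xi=(\ell(\one),-2\cdot\one,L\one)$ has $e_k(\xi)=M_k\one$, by \eqref{eq:rec} and \eqref{eq:M}.
It lies in $X_0$, so the $X_j$ are nonempty.

Let $\xi\in X_j$ with $j\ne0$.
Then $-e_0(J\xi)=e_0(\xi)\in K_0\setminus\{0\}$.
For $k\ne0$, equation \eqref{eq:J} gives
\[ e_k(J\xi)+e_0(J\xi)=\bigl(e_{-k}(\xi)+e_0(\xi)\bigr)+(M_k-2)e_0(\xi).\]
The first summand lies in $K_0$ whether or not $-k=j$, and so does the second.
Thus $JX_j\subseteq X_0$.

Lemma~\ref{lem:pingpong}, with $X=X_0$ and $Y=\bigcup_{j\ne0}X_j$, gives $\langle J,S\rangle=\ZZ/2\ast\ZZ/2N$.
This group has trivial centre, so no nontrivial reduced word in $J$ and $S$ is scalar.
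The same then holds for the generators $-J$ and $-S$ of the Dwork group, which satisfy $(-J)^2=(-S)^{2N}=I$.
Finally $\tr A=n$ and $\tr B=-1$, so Lemma~\ref{lem:thin} applies.
\end{proof}

\section{Pinched groups are thin}\label{sec:pinched}

The groups of this section are assembled from hypergeometric groups acting on real hyperbolic space, in which $-T$ acts as a Cartan involution; compare \cite{FMS14}.
The following lemma gives an explicit model of these building blocks. They need not be discrete.

\begin{lemma}\label{lem:block}
Let $h\ge0$ and $2\ge a_1>b_1>\dots>a_h>b_h\ge-2$.
There are a real quadratic space $V$ of signature $(1,2h)$, a vector $v$ with $\langle v,v\rangle=1$, and an isometry $D$ preserving each component of $\{\xi:\langle\xi,\xi\rangle>0\}$, with the following property.
If $\sigma=I-2v\langle v,\cdot\rangle$, then the characteristic polynomials of $D$ and $\sigma D$ are
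\[ (x-1)\prod_{j=1}^h(x^2-a_jx+1)\qquad\text{and}\qquad(x+1)\prod_{j=1}^h(x^2-b_jx+1).\]
\end{lemma}

\begin{proof}
By interlacing, the residues of $\prod_j(y-b_j)/(y-a_j)$ are positive. So there is $c\in\RR^h$ with
\[ \prod_j\frac{y-b_j}{y-a_j}=1+\sum_j\frac{c_j^2}{y-a_j}.\]
Let $Y=\diag(a_j)$. On $V=\RR\oplus\RR^h\oplus\RR^h$ put $v=(1,0,0)$ and
\[ Q(r,p,q)=r^2+r\,c\cdot(p+q)-\abs p^2-\abs q^2+p\cdot Yq,\qquad D(r,p,q)=(r,\ Yp-q+rc,\ p).\]
The form $Q$ is invariant under $q\mapsto Yp-q+rc$ and under exchanging $p$ and $q$, hence under $D$.
The characteristic polynomial of $D$ is the stated one.

Write $D^kv=(1,p_k,p_{k-1})$.
Then $\sum_{k\ge0} p_kx^k=x(1-x)^{-1}(1-xY+x^2)^{-1}c$, and $2\langle v,D^kv\rangle=2+c\cdot(p_k+p_{k-1})$.
Therefore
\[
 \frac{\det(I-x\sigma D)}{\det(I-xD)}=1+2\sum_{k\ge1}\langle v,D^kv\rangle x^k
 =\frac{1+x}{1-x}\Bigl(1+\sum_j\frac{c_j^2}{x+x^{-1}-a_j}\Bigr),
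\]
which gives the characteristic polynomial of $\sigma D$.

The maps $D$ and $\sigma D$ preserve the radical of $Q$ and agree on it.
They have no common eigenvalue, so $Q$ is nondegenerate.
Since $Q(v)=1$ and $Q\le0$ on the hyperplane $r=0$, the signature is $(1,2h)$.
The two components of $\{Q>0\}$ are distinguished by the sign of $r$, and $D$ preserves $r$.
\end{proof}

Let $\|\cdot\|$ denote the distance to the nearest integer. For $0<t<1/2$ put
\[ \nu(t)=\#\{j:\|\alpha_j\|<t\}-\#\{j:\|\beta_j\|<t\}.\]
Up to normalization this is the zigzag function that determines the Hodge numbers of the hypergeometric equation \cite{Fed18}.
All its jumps are even.
We call $(f,g)$ \emph{pinched} if
\[ \min\nu\ge2\qquad\text{and}\qquad\max\nu\le3\min\nu .\]
For example, let $(f_0,g_0)$ be any pair of degree $n_0\ge1$ with $f_0(-1)g_0(1)\ne0$.
Then the pair $((x-1)^kf_0,(x+1)^kg_0)$ is pinched for all $k\ge2n_0$.
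The pairs for which $\nu$ takes just the values $2$ and $4$ have weight three, and belong to the setting of \cite{Fil21,YZ26}.

\begin{theorem}\label{thm:pinched}
\begin{enumerate}
\item[(i)] If $(f,g)$ is pinched, then $\Gamma(f,g)=\langle A\rangle\ast\langle T\rangle$. This group is $\ZZ\ast\ZZ$ for even $n$ and $\ZZ\ast\ZZ/2$ for odd $n$, and it contains no scalar other than $I$.
\item[(ii)] If moreover $n\ge4$ and $f,g$ are integral, then $\Gamma(f,g)$ is Zariski dense in $\Sp(n,\CC)$ or $\mathrm O(n,\CC)$ respectively, and it is thin.
\item[(iii)] For every $\mu\ge2$ there is a real pair $(f,g)$ with $\min\nu=\mu$ and $\max\nu=3\mu+2$, the next possible value after $3\mu$, for which $\Gamma(f,g)$ is not $\langle A\rangle\ast\langle T\rangle$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Let $\mu=\min\nu$.
The root $1$ of $f$ has multiplicity $\nu(0^+)$, and the root $-1$ of $g$ has multiplicity $\nu(\frac12^-)$.
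An upward jump of $\nu$ by $2k$ at $t$ corresponds to roots $e^{\pm2\pi it}$ of $f$ of multiplicity $k$, and a downward jump corresponds in the same way to roots of $g$.
In particular $\mu\equiv n\pmod 2$.

For $1\le i\le\mu$, let $\nu_i$ equal $3$ where $\nu\ge\mu+2i$ and $1$ elsewhere.
By pinching, $\nu=\sum_i\nu_i$, and each $\nu_i$ jumps only in the direction in which $\nu$ does.
The set $\{\nu_i=3\}$ is a union of intervals, with endpoints $0\le t_1<t_1'<\dots<t_h<t_h'\le\frac12$.
Apply Lemma~\ref{lem:block} with $a_j=2\cos2\pi t_j$ and $b_j=2\cos2\pi t_j'$ to obtain $V_i,v_i,D_i,\sigma_i$.
The characteristic polynomials of the $D_i$ have product $f$, and those of the $\sigma_iD_i$ have product $g$.

Let $K_i\subset V_i$ be the closure of the component of $\{\langle\xi,\xi\rangle>0\}$ containing $v_i$.
It is a convex cone containing no line.
It is preserved by $D_i^{\pm1}$ and by $-\sigma_i$, and $\langle v_i,\cdot\rangle\ge0$ on it.
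Form the orthogonal sum $V=\bigoplus V_i$, and put $D=\bigoplus D_i$ and $K=\bigoplus K_i$.
Let $V_0$ be the span of the orthonormal vectors $v_1,\dots,v_\mu$.
For a $\mu\times\mu$ matrix $X$, let $\widehat X$ act by $X$ on $V_0$ and trivially on $V_0^\perp$.

Let $M$ be the lower triangular $\mu\times\mu$ matrix with $1$ on the diagonal and $2$ everywhere below it.
Let $\Pi$ be the matrix with all entries $1$, and let $M'=M-2\Pi=-M^{t}$.
The maps $\widehat MD$ and $\widehat{M'}D$ are block triangular, with diagonal blocks $D_i$ and $\sigma_iD_i$ respectively.
Their difference has rank one. By (a) we may take
\[ A=\widehat MD,\qquad B=\widehat{M'}D .\]
With $E=\diag((-1)^{\mu-i})$, one checks that
\[ EME=M^{-1},\qquad \Pi M^{-1}=\Pi E,\qquad EM^{-1}\Pi=(-1)^{\mu-1}\Pi .\]
Thus $T=\widehat\tau$ with $\tau=I-2\Pi E$.
If $\mu$ is even, then $\Pi E\Pi=0$, so $\tau^k=I-2k\Pi E$ for all $k\in\ZZ$.
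If $\mu$ is odd, then $\Pi E\Pi=\Pi$ and $\tau^2=I$.
In that case we use only the exponents $k\in\{0,1\}$, for which the same formula holds.
In both cases $T^k$ is not scalar for $k\ne0$.

A nontrivial element of $\ZZ\ast\ZZ$ or $\ZZ\ast\ZZ/2$ is conjugate either to such a $T^k$ or to a word
\[ w=A^{\epsilon_1}T^{k_1}\cdots A^{\epsilon_r}T^{k_r},\qquad r\ge1,\quad\epsilon_j=\pm1,\]
in which $k_j\ne0$ whenever $\epsilon_j\ne\epsilon_{j+1}$, with indices modulo $r$.
We must show that $w$ is not scalar.

Let $\widetilde E$ act on $V_i$ by $(-1)^{\mu-i}$.
It commutes with $D$, so $A^{-1}=\widetilde ED^{-1}\widetilde E\widehat M^{-1}$.
Substituting this and $A=\widehat MD$ shows that $w$ is conjugate to $D^{\epsilon_1}X_1\cdots D^{\epsilon_r}X_r$.
Here $X_j$ acts by a sign on each $v_i^\perp\subset V_i$, and it acts on $V_0$ as follows, with $k=k_j$:
\[
\begin{array}{c|l}
(\epsilon_j,\epsilon_{j+1})&\text{matrix of }X_j\text{ on }V_0\\ \hline
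(+,+)&\tau^kM=M-2k\Pi\\
(-,-)&EM^{-1}\tau^kE=M+2(-1)^\mu k\Pi\\
(+,-)&\tau^kE=E-2k\Pi\\
(-,+)&EM^{-1}\tau^kM=E+2(-1)^\mu k\Pi
\end{array}
\]
In the last two rows $k\ne0$.
Using $M-2\Pi=-M^t$ and $\mu\ge2$, we see that each of these matrices is $\pm(I+Z_j)$, where $Z_j$ has nonnegative entries and a positive off-diagonal entry.
Consequently
\[ \pm X_j=O_j+N_j,\qquad N_j\xi=\sum_{i,l}(Z_j)_{il}\langle v_l,\xi\rangle v_i,\]
where $O_j$ acts on each $V_i$ as $I$ or as $-\sigma_i$.

Expand the product $w'=\prod_jD^{\epsilon_j}(O_j+N_j)$, which is conjugate to $\pm w$.
Every term preserves $K$.
Choose $i\ne l$ with $(Z_r)_{il}>0$.
The term $D^{\epsilon_1}O_1\cdots D^{\epsilon_{r-1}}O_{r-1}D^{\epsilon_r}N_r$ sends $v_l$ to a vector with nonzero component in $V_i$.
As $K_i$ contains no line, $w'v_l$ also has a nonzero component in $V_i$.
So $w$ is not scalar.

(ii) We have $f(0)=(-1)^n$, $g(0)=1$ and
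\[ \tr A-\tr B=2\pi\int_0^{1/2}\nu(t)\sin2\pi t\,dt>0,\]
so Lemma~\ref{lem:thin} applies.

(iii) For $0<a<2$ take $f=(x-1)^\mu(x^2-ax+1)^{\mu+1}$ and $g=(x+1)^{3\mu+2}$.
Then $\nu$ takes the two values $\mu$ and $3\mu+2$.
Write $T=I+v\lambda$ with a vector $v$ and a linear form $\lambda$. Then
\[ 1-\sum_{k\ge1}\lambda(A^kv)x^k=\frac{\det(I-xB)}{\det(I-xA)}=\frac{(1+x)^{3\mu+2}}{(1-x)^\mu(1-ax+x^2)^{\mu+1}}.\]
The Taylor coefficients of the right side are polynomials in $a$, and they are all positive at $a=2$.
At $a=0$ the poles at $\pm i$ dominate: the $k$th coefficient is $k^\mu\operatorname{Re}(c\,i^k)+O(k^{\mu-1})$ with $c\ne0$.
This is negative for some $k\ge1$.
For that $k$ there is $a\in(0,2)$ with $\lambda(A^kv)=0$.
By (b), $\lambda$ is a multiple of the invariant Hermitian pairing with $v$, so $\lambda(A^{-k}v)=0$ as well.
Hence $T$ commutes with $A^kTA^{-k}$.
Since $A$ has infinite order, this relation does not hold in $\langle A\rangle\ast\langle T\rangle$.
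\end{proof}

\section{A positive proportion of hypergeometric groups are thin}

It remains to show that pinched pairs are common.

\begin{theorem}\label{thm:proportion}
There is a constant $c>0$ such that, for every $n\ge4$, at least $c\,\abs{\cH_n}$ of the pairs $(f,g)\in\cH_n$ give a group that is thin and Zariski dense in $\Sp(n,\CC)$ ($n$ even) or $\mathrm O(n,\CC)$ ($n$ odd).
\end{theorem}

We use Fristedt's device \cite{Fri93} of conditioning independent multiplicities.
Write $f/g=\prod_d\Phi_d^{k_d}$, where $\Phi_d$ is the $d$th cyclotomic polynomial.
Put $w_d=\varphi(d)/2$, which is an integer for $d\ge3$, and
\[ X_d=w_d\bigl(\max(k_d,0),\ \max(-k_d,0)\bigr).\]
Then $\cH_n$ is identified with the set of finitely supported integer sequences $(k_d)$ such that $k_1\equiv k_2\equiv n\pmod2$ and $X:=\sum_dX_d$ equals $(n/2,n/2)$.

For $0<s<1$, let the $k_d$ be independent random variables, with $\PP(k_d=k)$ proportional to $e^{-sw_d\abs k}$.
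Here $k$ ranges over $n+2\ZZ$ for $d\le2$ and over $\ZZ$ for $d\ge3$.
Below, $c$ and $C$ denote positive constants independent of $n$ and $s$.
For each fixed $r\ge1$ we have
\begin{equation}\label{eq:moments}
 \EE\abs{X_d}^r=O\bigl(s^{-r}e^{-sw_d/2}\bigr),\qquad \sum_d\EE\abs{X_d}^r=O(s^{-r-1}).
\end{equation}
The first bound follows by summing a geometric series.
The second then follows from $\#\{d:\varphi(d)\le x\}=O(x)$ \cite{Bat72}.
The sequence $(k_d)$ is almost surely finitely supported, and conditionally on $X=(n/2,n/2)$ it is uniform on $\cH_n$.

The two coordinates of $\EE X$ are equal, are continuous in $s$, and tend to infinity as $s\to0$.
For large $n$ we may therefore choose $s$ with $\EE X=(n/2,n/2)$, and then $s\to0$ as $n\to\infty$.
Put $D=s^{-1/4}$ and $X'=\sum_{d>D}X_d\in\ZZ^2$.

\begin{lemma}\label{lem:local}
For small $s$ and all $x\in\ZZ^2$ we have $\PP(X'=x)\le Cs^3$.
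If $\abs{x-\EE X'}\le s^{-4/3}$, then also $\PP(X'=x)\ge cs^3$.
\end{lemma}

\begin{proof}
For $\theta\in[-\frac12,\frac12]^2$ let $\psi_d(\theta)=\EE e^{2\pi i\theta\cdot X_d}$ and $\psi=\prod_{d>D}\psi_d$.
Let $\vartheta$ be a coordinate of $\theta$ of largest absolute value.
Suppose that $d\ge3$ and $w_d\le1/s$, and put $\rho=e^{-sw_d}$.
Sum the geometric series over the values of $k_d$ of the sign corresponding to $\vartheta$, including zero, and bound the rest trivially. This gives
\begin{equation}\label{eq:char}
 \abs{\psi_d(\theta)}\le\frac1{1+\rho}\Bigl(\frac{1-\rho}{\abs{1-\rho e^{2\pi iw_d\vartheta}}}+\rho\Bigr)
 \le\exp\Bigl(-c\min\Bigl(1,\frac{\|w_d\vartheta\|^2}{s^2w_d^2}\Bigr)\Bigr).
\end{equation}
For the second inequality, use $\abs{1-\rho e^{2\pi iu}}^2=(1-\rho)^2+4\rho\sin^2\pi u$, together with $1-\rho\le sw_d$ and $\rho\ge1/e$.

If $\abs\vartheta\le s$, apply \eqref{eq:char} to all $d\in(D,1/s]$.
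For these $\|w_d\vartheta\|=w_d\abs\vartheta$, so
\begin{equation}\label{eq:major}
 \abs{\psi(\theta)}\le\exp(-c\abs\theta^2/s^3).
\end{equation}

Suppose that $\abs\vartheta>s$.
Call $d\in(D,s^{-1/3}]$ \emph{exceptional} if $\vartheta$ is at distance less than $s$ from a fraction with denominator $w_d$.
Two exceptional numbers $d,d'$ cannot have coprime weights $w_d,w_{d'}$.
Indeed, the two fractions would differ by less than $2s<1/(w_dw_{d'})$.
They would then be equal, hence integral, contradicting $\abs\vartheta>s$.
The interval $(D,s^{-1/3}]$ contains at least $c\log^2(1/s)$ numbers of the form $2^a3^b$.
By the prime number theorem in progressions, it contains at least as many primes congruent to $11$ modulo $12$.
The weights in the first set have no prime factors other than $2$ and $3$, and those in the second set are prime to $6$.
So one of the two sets has no exceptional member, and \eqref{eq:char} gives
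\[ \abs{\psi(\theta)}\le\exp\bigl(-c\log^2(1/s)\bigr)=o(s^3).\]

The upper bound now follows from $\PP(X'=x)=\int\psi(\theta)e^{-2\pi i\theta\cdot x}\,d\theta$.
For the lower bound, substitute $\theta=s^{3/2}\eta$.
Let $\Sigma$ be the covariance matrix of $s^{3/2}X'$, which is bounded by \eqref{eq:moments}.
Fix $R\ge1$.
Taylor expansion and the case $r=3$ of \eqref{eq:moments} give
\[ \psi(\theta)e^{-2\pi i\theta\cdot x}=\exp(-2\pi^2\,\eta\cdot\Sigma\eta)+o(1),\]
uniformly for $\abs\eta\le R$ and $\abs{x-\EE X'}\le s^{-4/3}$.
This range contributes at least $(c-o(1))s^3$ to the integral, with $c$ independent of $R$.
By \eqref{eq:major} and the bound for $\abs\vartheta>s$, the rest has absolute value at most $(Ce^{-cR^2}+o(1))s^3$.
It suffices to take $R$ large.
\end{proof}

For $d\ge3$ and $0<t<1/2$ let
\[ \Delta_d(t)=\#\{a\in(\ZZ/d)^\times:\|a/d\|<t\}-2t\varphi(d).\]
For a set $I$ of integers $d\ge3$, put $\Delta_I=\sup_t\bigl|\sum_{d\in I}k_d\Delta_d(t)\bigr|$.

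\begin{lemma}\label{lem:discrepancy}
If all elements of $I$ are at least $z\ge3$, then $(\EE\Delta_I^{48})^{1/48}\le Cs^{-1}z^{-1/3}$.
\end{lemma}

\begin{proof}
By summing over dyadic ranges, we may assume that $I\subseteq[z,2z)$.
By M\"obius inversion, $\abs{\Delta_d(t)}$ is at most the number of divisors of $d$.
So $\abs{\Delta_d(t)}/w_d\le Cd^{-7/8}$.
The $k_d$ are independent and symmetric, and their $L^{48}$ norms are at most $C/(sw_d)$ by \eqref{eq:moments}.
For fixed $t$, the inequalities of Khintchine and Minkowski therefore bound the $L^{48}$ norm of $\sum_{d\in I}k_d\Delta_d(t)$ by
\[ Cs^{-1}\Bigl(\sum_{d\in I}d^{-7/4}\Bigr)^{1/2}\le Cs^{-1}z^{-3/8}.\]
The same bound holds for one-sided limits in $t$.
The sum is affine between consecutive fractions with denominator less than $2z$, so $\Delta_I$ is the maximum of $O(z^2)$ such limits in absolute value.
Taking this maximum costs a factor $O(z^{2/48})$, and $\frac2{48}-\frac38=-\frac13$.
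\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:proportion}]
Each $\cH_n$ with $n\ge4$ contains the Dwork pair, so by Theorems~\ref{thm:even} and~\ref{thm:odd} we may assume that $n$ is large.
By Lemma~\ref{lem:discrepancy} there is a constant $H\ge1$ such that $\PP(\Delta_{[3,D]}\le H/s)\ge3/4$.
Let $\mathcal E$ be the event
\[
 \Delta_{[3,D]}\le\frac Hs,\qquad \Bigl|\sum_{3\le d\le D}X_d\Bigr|\le\frac12s^{-4/3},\qquad k_1,\,-k_2\in\Bigl[\frac{6H}s,\frac{10H}s\Bigr].
\]
The second condition fails with probability $o(1)$, because $\sum_{d\le D}\EE\abs{X_d}=O(s^{-5/4})$.
The third is independent of the first two and has probability at least $c$.
So $\PP(\mathcal E)\ge c$.

The event $\mathcal E$ depends only on the $k_d$ with $d\le D$.
When it holds, the point $x=(n/2,n/2)-\sum_{d\le D}X_d$ lies in $\ZZ^2$, and
\[ \abs{x-\EE X'}=\Bigl|\sum_{d\le D}(\EE X_d-X_d)\Bigr|\le s^{-4/3}.\]
Conditioning on these $k_d$ and using Lemma~\ref{lem:local}, we obtain
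\[ \PP\bigl(\mathcal E\text{ and }X=(n/2,n/2)\bigr)\ge cs^3,\qquad \PP\bigl(X=(n/2,n/2)\bigr)\le Cs^3 .\]
By Lemma~\ref{lem:discrepancy} and Markov's inequality, $\PP(\Delta_{(D,\infty)}>H/s)=O(D^{-16})=O(s^4)$.
Hence a proportion at least $c$ of the pairs in $\cH_n$ satisfy both $\mathcal E$ and $\Delta_{(D,\infty)}\le H/s$.

For any pair in $\cH_n$ we have $\sum_d k_d\varphi(d)=0$, and therefore
\[ \nu(t)=(1-2t)k_1+2t(-k_2)+\sum_{d\ge3}k_d\Delta_d(t).\]
For the pairs just found, this lies between $4H/s$ and $12H/s$.
These pairs are pinched, and Theorem~\ref{thm:pinched} completes the proof.
\end{proof}

\end{document}
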